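\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{{\mathcal U}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{Failure of the Entropy Rate Criterion in One Space Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Dafermos's entropy rate criterion selects the weak solution of a system of conservation laws whose total entropy decreases fastest. In one space dimension it has been tested on piecewise smooth solutions and on wave fans. We show that against general bounded weak solutions it rejects the classical shocks. For a generic $n\times n$ system with a convex entropy, no piecewise smooth solution containing a sufficiently weak Lax shock is admissible. For the Euler equations of an ideal gas, with any $\gamma>1$, every shock of any strength produces entropy more slowly than another solution with the same data. That solution depends on one space variable and satisfies the local entropy inequality. The same is true of isentropic flow with $1\le\gamma<3$.
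\end{abstract}

\section*{Introduction}

Clausius ended his memoir of 1865 \cite{Clausius} with two sentences: ``Die Energie der Welt ist constant. Die Entropie der Welt strebt einem Maximum zu.'' The second gives the direction in which entropy moves, and leaves its speed open.

For hyperbolic conservation laws, whose weak solutions are not determined by their data, Dafermos \cite{Daf73} proposed that the speed should decide. His \emph{entropy rate criterion} admits a weak solution if no other weak solution branches off from it with a faster decrease of the total mathematical entropy, which is the negative of the physical one. The first question about such a rule is whether it accepts the ordinary shock waves of Lax \cite{Lax}.

In one space dimension the evidence has been largely favourable. Dafermos \cite{Daf73} justified the criterion for piecewise smooth solutions of a single equation and of the equations of elastic media. For gas dynamics, in the same class, Hsiao \cite{Hsiao} found that it agrees with the viscosity criterion when $\gamma\ge5/3$, though not always when $\gamma<5/3$. Self-similar wave fans are treated in \cite{KS,Daf09}. These results restrict the competing solutions. They leave open whether a shock is admissible among all bounded weak solutions.

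In two dimensions there are counterexamples built by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. Chiodaroli and Kreml \cite{CK} found Riemann data for isentropic flow, $1\le\gamma<3$, whose classical solution is rejected. Markfelder \cite{Mark} did the same for a local form of the criterion. Chiodaroli, Feireisl, Kreml and Markfelder \cite{CFKM} gave an example for the full Euler system with $\gamma=5/3$, and conjectured that examples exist for $5/3\le\gamma\le2$. All these constructions concern particular data and use the second space variable in an essential way.

Here we answer the question in one dimension, negatively. We place a thin wedge of small, rapid oscillations beside the shock. The oscillations store some entropy, but they also change the mean flux, and with it the dissipation in the shock. We compute both effects to first order and show that the second can be made to prevail. The competing solutions are not piecewise smooth, so there is no conflict with \cite{Daf73,Hsiao}.

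The proof uses several known devices. Fans of relaxed states are due to Chiodaroli, De Lellis and Kreml \cite{CDK}. Fans close to the classical solution were compared with it by their energy in \cite{CK} and by their action in \cite{GGKS}. The passage from laminates to exact solutions follows M\"uller and \v Sver\'ak \cite{MS}, in the Baire category form of \cite{Kirchheim,DS}. In one dimension, Chen, Vasseur and Yu \cite{CVY} constructed non-unique solutions of $2\times2$ systems with a non-degenerate quadratic flux. Krupa \cite{Krupa} constructed non-unique entropy solutions for a special non-convex pressure. Closest to our treatment of gas dynamics is the work of Lorent and Peng \cite{LP}, who obtain small oscillatory energy-conserving solutions of the $p$-system. We need a version of their splitting theorem, which we prove in Section 5.

Five sections follow. Section 1 states the criterion and explains the mechanism on an example. Section 2 computes the change of total entropy caused by a wedge next to a shock of an arbitrary system. Section 3 fills such wedges with exact solutions. Section 4 proves the result for generic systems (Theorem~\ref{general}). Section 5 treats gas dynamics, where the shock may have any strength and the competitor satisfies the entropy inequality (Theorem~\ref{gas}).

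\section{The entropy rate criterion}

Consider a strictly hyperbolic system
\begin{equation}\label{cl}
u_t+f(u)_x=0,
\end{equation}
with $f$ smooth on an open convex subset of $\R^n$. Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $Df$, and let $r_i,l_i$ be smooth right and left eigenvectors with $l_ir_j=\delta_{ij}$. Let $(\eta,q)$ be a smooth entropy pair, $Dq=D\eta\,Df$, with $D^2\eta>0$. Then $D^2\eta(r_i,r_j)=0$ for $i\ne j$. For any function $F$ we write
\[
F(u'|u)=F(u')-F(u)-DF(u)(u'-u).
\]
Weak solutions take values in a compact set of states, and we always use the representative that is weak-$*$ continuous in $t$. An \emph{entropy solution} also satisfies $\eta(u)_t+q(u)_x\le0$.

Let $u$ and $\bar u$ be weak solutions up to some time $t_1>t_0$. Suppose that they agree for $t\le t_0$ and for large $|x|$, and put
\begin{equation}\label{H}
H(t)=\int_\R\big(\eta(u(t,x))-\eta(\bar u(t,x))\big)\dd x .
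\end{equation}
We say that $\bar u$ \emph{violates the entropy rate criterion at $t_0$} if there is such a $u$ for which the right derivative $H'(t_0+)$ exists and is negative. This is the definition of \cite{Daf73}, written with a difference so that the total entropy need not be finite. It does not require $u$ to be an entropy solution.

The following formal calculation is not used later, but it shows what to look for. Take $f=u^2/2$ and the stationary shock from $1$ to $-1$. In a wedge $s't<x<\sigma t$ let $u$ oscillate about a mean $w$ with variance $2\e$. The mean flux there is $f(w)+\e$, and the mean entropy is about $\eta(w)+\e\eta''(w)$. To first order the jump conditions give $w=-1+\e/(1+\sigma)$ and $s'=-\sigma\e/(2+2\sigma)$, and hence
\[
H(t)\approx\e\sigma t\left[\eta''(-1)-\frac{\eta(1|-1)}{2(1+\sigma)}\right].
\]
For quadratic $\eta$ the bracket is positive and tends to zero with $\sigma$. If $\eta'''>0$ it is negative for small $\sigma$. The standard example is therefore a borderline case.

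\section{Fans near a Lax shock}

Let $U_0(\xi)$, $\xi=x/t$, be a Lax $k$-shock from $u_-$ to $u_+$ with speed $s$:
\[
[f]=s[u],\qquad \lambda_{k-1}(u_-)<s<\lambda_k(u_-),\qquad\lambda_k(u_+)<s<\lambda_{k+1}(u_+).
\]
Brackets denote right value minus left value, and subscripts $\pm$ denote evaluation at $u_\pm$. We assume Majda's non-degeneracy condition \cite{Majda}:
\begin{equation}\label{majda}
r_i(u_-)\ \ (i<k),\qquad [u],\qquad r_i(u_+)\ \ (i>k)\qquad\text{form a basis of }\R^n .
\end{equation}
It holds for all sufficiently weak shocks. By \eqref{majda} there is a unique covector $\Phi$ such that, with $\Psi_\pm=D\eta_\pm-\Phi$,
\begin{equation}\label{Phi}
\Psi_-r_i(u_-)=0\ \ (i<k),\qquad\Phi[u]=[\eta],\qquad\Psi_+r_i(u_+)=0\ \ (i>k).
\end{equation}
Set $b_\pm=\Psi_\pm(Df_\pm-s)^{-1}$. Since $f(u_\mp|u_\pm)=\pm(Df_\pm-s)[u]$, we have
\begin{equation}\label{key}
b_+f(u_-|u_+)=\eta(u_-|u_+),\qquad b_-f(u_+|u_-)=\eta(u_+|u_-).
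\end{equation}

We now insert a wedge with mean state $w$, mean flux $f(w)+R(w,\e)$ and mean entropy $\eta(w)+d(w,\e)$. Here $R$ and $d$ are given smooth functions that vanish for $\e=0$. Put $Q=\partial_\e R(u_+,0)$ and $d_0=\partial_\e d(u_+,0)$.

\begin{prop}\label{fan}
Let $s<\sigma<\lambda_{k+1}(u_+)$. For small $\e$ there are $u_l,w,u_r,s'$, within $O(\e)$ of $u_-,u_+,u_+,s$, such that $u_-$ is joined to $u_l$ by waves of the families $i<k$, $u_r$ is joined to $u_+$ by waves of the families $i>k$, and
\begin{equation}\label{RH}
f(w)+R-f(u_l)=s'(w-u_l),\qquad f(w)+R-f(u_r)=\sigma(w-u_r).
\end{equation}
Let $U_\e(\xi)$ be the resulting fan, equal to $w$ for $s'<\xi<\sigma$. Then
\begin{equation}\label{Gamma}
\begin{aligned}
\Gamma(\e)&:=\int_\R\big(\eta(U_\e)-\eta(U_0)\big)\dd\xi+(\sigma-s')\,d(w,\e)\\
&\phantom{:}=\e(\sigma-s)\Big[d_0-\Psi_+(Df_+-\sigma)^{-1}Q\Big]+o(\e).
\end{aligned}
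\end{equation}
The small waves may be taken along the Hugoniot curves. For genuinely nonlinear or linearly degenerate families they may instead be taken along Lax's admissible wave curves.
\end{prop}

\begin{proof}
The unknowns are $w$, $s'$ and the $n-1$ strengths of the small waves. With dots for $\e$-derivatives at $0$, the linearization of \eqref{RH} is
\begin{equation}\label{lin}
(Df_+-s)\dot w+Q-(Df_--s)\dot u_l-\dot s'[u]=0,\qquad \dot w=\dot u_r-(Df_+-\sigma)^{-1}Q .
\end{equation}
Here $\dot u_l$ lies in the span of the $r_i(u_-)$, $i<k$, and $\dot u_r$ in the span of the $r_i(u_+)$, $i>k$. By \eqref{majda} this system is uniquely solvable, and the implicit function theorem gives the fan.

Away from the jumps of a fan, $(q-\xi\eta)'+\eta=0$. Hence the integral in \eqref{Gamma} is the sum of $[q]-\xi[\eta]$ over the jumps of $U_\e$, minus the same quantity for $U_0$. At a jump of size $O(\e)$,
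\begin{equation}\label{small}
[q]-\xi[\eta]=D\eta\,\big([f]-\xi[u]\big)+O(\e^2).
\end{equation}
So the small waves contribute $O(\e^2)$, and the jump at $\sigma$ contributes $\e D\eta_+Q+O(\e^2)$.

The contribution of the jump at $s'$ has derivative
\[
D\eta_+(Df_+-s)\dot w-D\eta_-(Df_--s)\dot u_l-\dot s'[\eta].
\]
Subtract $\Phi$ times the first equation of \eqref{lin}. By \eqref{Phi}, what remains is $\Psi_+(Df_+-s)\dot w-\Phi Q$. The derivative of the integral is therefore
\[
\Psi_+Q-\Psi_+(Df_+-s)(Df_+-\sigma)^{-1}Q=-(\sigma-s)\Psi_+(Df_+-\sigma)^{-1}Q .\qedhere
\]
\end{proof}

It follows that $\Gamma'(0)<0$ for $\sigma$ close to $s$, provided that
\begin{equation}\label{test}
b_+Q>d_0 .
\end{equation}
By the reflection $x\mapsto-x$, $f\mapsto-f$, a wedge on the left of the shock has the same effect if $b_-Q>d_0$, with $Q$ and $d_0$ evaluated at $u_-$. It remains to find pairs $(Q,d_0)$ that are produced by exact solutions.

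\section{Convex integration in one space dimension}

Let $V$ be a linear space of pairs $z=(z^0,z^1)$ of densities and fluxes, and consider the linear system
\begin{equation}\label{L}
\partial_tz^0+\partial_xz^1=0 .
\end{equation}
We use three spaces:
\[
V_1=\R^n\times\R^n,\qquad V_2=\big\{\big((\rho,m,E),(m,\Pi,G)\big)\big\},\qquad V_3=V_2\cap\{\Pi=2E\}.
\]
In each of them, potentials generate solutions of \eqref{L}. In $V_1$ take $z=(\chi_x,-\chi_t)$. In $V_2$ take $(\rho,m,\Pi)=(\psi_{xx},-\psi_{xt},\psi_{tt})$ and $(E,G)=(\chi_x,-\chi_t)$. In $V_3$ specialize to $\psi=\beta_x$, $\chi=\beta_{tt}/2$.

Let $\Lambda$ be the set of $\hat z\in V$ with $\hat z^1=\lambda\hat z^0$ for some real $\lambda$. To \emph{split} a point is to replace it by the endpoints of a segment through it with direction in $\Lambda$, with barycentric weights. A \emph{laminate in $\U$} is a probability measure obtained from one point by finitely many splittings along segments contained in $\U$. We recall a standard fact.

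\begin{enumerate}
\item[(P)] Let $\nu$ be a laminate in an open set $\U$, with barycentre $z$. In any square there is a smooth compactly supported solution $\varphi$ of \eqref{L} such that $z+\varphi$ takes values in $\U$ and equals the atoms of $\nu$ on finitely many disjoint open rectangles. The proportions of the square so occupied can be made arbitrarily close to the weights of $\nu$, and $\varphi$ can be taken in any weak $L^2$ neighbourhood of zero.
\end{enumerate}

For one splitting, take a smooth periodic profile of mean zero that approximates the two-valued one. Let it travel with speed $\lambda$ at high frequency, and multiply its periodic potential by a cut-off equal to one on most of the square. For further splittings, repeat this in squares where the previous function is constant.

\begin{lemma}\label{baire}
Let $\U\subset V$ be bounded and open, and let $K\subset V$ be closed. Suppose that every point of $\U$ is the barycentre of laminates in $\U$ supported arbitrarily close to $K$. Let $O\subset\R^2$ be open and $z_0:O\to\U$ continuous. Then there is a bounded solution $\varphi$ of \eqref{L} on $\R^2$, vanishing outside $O$, with $z_0+\varphi\in K\cap\overline\U$ a.e.\ in $O$.
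\end{lemma}

\begin{proof}
By decomposing $O$ we may assume that it is a square. Let $X_0$ be the set of solutions $\varphi\in C_c^\infty(O)$ of \eqref{L} with $z_0+\varphi\in\U$. Its weak closure $X$ in $L^2$ is compact and metrizable. The inclusion of $X$ in $L^2$ is a pointwise limit of continuous maps, namely mollifications, so it has a point of continuity $\varphi$. Choose $\varphi_j\in X_0$ converging to $\varphi$ weakly, and hence strongly.

Freeze $z_0+\varphi_j$ on finitely many small disjoint squares that nearly fill $O$. In each of them apply (P) to a laminate supported close to $K$. This gives $\psi_j\rightharpoonup0$ with $\varphi_j+\psi_j\in X_0$ and
\[
\|\psi_j\|_{L^2}^2\ge\frac12\int_O\operatorname{dist}(z_0+\varphi_j,K)^2 .
\]
Continuity at $\varphi$ forces $\psi_j\to0$ strongly. Hence $z_0+\varphi\in K\cap\overline\U$ a.e.
\end{proof}

In our applications an open part of $V$ carries smooth coordinates $(u,a,Z)$, in which the constitutive set is $K=\{a=0,\ Z=0\}$. Here $u$ ranges over an open set $B$, $a\in\R^J$, and the scalar $Z$ may be absent. We only use compact parts of $K$. Write $|a|=\sum|a_i|$, and call a state \emph{$\omega$-balanced} if
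\[
a_i\ge\omega|a|>0\quad\text{for all }i,\qquad|Z|<|a|^2 .
\]
We shall verify that any one of the $a_i$ can be halved, in the following sense.

\begin{enumerate}
\item[(S)] For each $\omega>0$ and compact $B'\subset B$ there is $C$ with the following property. For every $i$, each $\omega$-balanced state with $u\in B'$ and $|a|\le1/C$ can be split into two states $(u',a',Z')$ that satisfy
\[
|u'-u|\le C|a|^{1/2},\qquad\big|a'-a+\tfrac12a_i\mathbf e_i\big|\le C|a|^{3/2},\qquad Z'=0 .
\]
\end{enumerate}

A \emph{round} consists in applying (S) for $i=1,\dots,J$ in turn. Let $\nu_N$ denote the laminate obtained from a given state by $N$ rounds.

\begin{lemma}\label{hull}
Assume {\rm(S)}, and fix $\omega$ and $B'$. There is $C$ such that every $\omega$-balanced $\bar z$ with $\bar u\in B'$ and $|\bar a|\le1/C$ lies in an open set $\U(\bar z)$, of diameter at most $C|\bar a|^{1/2}$, which satisfies the hypothesis of Lemma~\ref{baire}. Each $\nu_N$ is a laminate in $\U(\bar z)$, and its atoms are $(\omega/2)$-balanced with $|a|\le(9/16)^N|\bar a|$.
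\end{lemma}

\begin{proof}
Start a round from an $(\omega/2)$-balanced state with $u$ near $B'$ and $|a|$ small. The intermediate states are $(\omega/5)$-balanced. The final states have $Z'=0$ and $a'=a/2+O(|a|^{3/2})$. So for some $C_1$,
\[
|a'|^{1/2}\le\tfrac34|a|^{1/2},\qquad|u'-u|\le C_1|a|^{1/2},\qquad\Big|\frac{a_i'}{|a'|}-\frac{a_i}{|a|}\Big|\le C_1|a|^{1/2}.
\]
Put $L=4C_1$, and let $\W$ be the open set defined by $a\ne0$, $|Z|<|a|^2$ and
\[
|u-\bar u|+L|a|^{1/2}<2L|\bar a|^{1/2},\qquad\frac{a_i}{|a|}-L|a|^{1/2}>\frac\omega2\quad\text{for all }i .
\]
For small $|\bar a|$ this set contains $\bar z$, and a round takes its points to points of $\W$.

Let $\U(\bar z)$ be obtained from $\W$ by repeatedly adjoining all segments with direction in $\Lambda$ whose endpoints are already present. Each step preserves openness and stays in the convex hull of $\W$. Every point of $\U(\bar z)$ splits into points of $\W$, and further rounds bring these arbitrarily close to $K$. All the segments used lie in $\U(\bar z)$.
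\end{proof}

The criterion involves the entropy at every instant, and not only its time averages. The next lemma gives the necessary control.

\begin{lemma}\label{slices}
Let $\bar z$ be as in Lemma~\ref{hull}, and let $\eta$ be a continuous function of $z^0$ for which $\bar\eta=\lim_N\int\eta\dd\nu_N$ exists. Let
\[
O=\{0<t<t_1,\ X_1(t)<x<X_2(t)\},
\]
where $X_1,X_2$ are $C^1$ and vanish at $0$, and $\ell=X_2'(0)-X_1'(0)>0$. Let $z_0:O\to\U(\bar z)$ be continuous and tend to $\bar z$ at the origin. Then $\varphi$ in Lemma~\ref{baire} can be chosen so that
\[
\lim_{t\downarrow0}\frac1t\int_{X_1(t)}^{X_2(t)}\eta(z_0+\varphi)\dd x=\ell\,\bar\eta .
\]
\end{lemma}

\begin{proof}
Apply (P) to $\nu_N$ in the unit square, with total error at most $1/N$ in the proportions. Extend the result to a function $\varphi_N$ that is periodic under the translations $(t,x)\mapsto(t+1,x)$ and $(t,x)\mapsto(t+\sqrt2,x+1)$. The multiples of $\sqrt2$ are equidistributed modulo one. Hence the fraction of a horizontal segment $t=\text{const}$ covered by copies of a given rectangle tends to the area of that rectangle as the segment grows, uniformly in its position.

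Near the origin, cut $O$ into pieces $O_j$ by the lines $t-x/M=2^{-j}$, where $M>2\max|X_i'(0)|$. A horizontal line meets at most three pieces, each in an interval. For large $j$, insert in $O_j$ all complete cells of a finely rescaled copy of $\varphi_{N(j)}$. Let $N(j)\to\infty$ so slowly that the sum of $z_0$ and the inserted function stays in $\U(\bar z)$, and stays in $\U(z')$ on each rectangle that carries an atom $z'$. This is possible because these sets are open and $z_0\to\bar z$.

The sides of $O_j$ are Lipschitz graphs over the $t$-axis. So on a horizontal line, the incomplete cells occupy a length comparable to the cell size. With cells small enough, the lengths occupied in $O_j$ by the atoms therefore agree with the weights of $\nu_{N(j)}$ up to a total error $o(2^{-j})$, on every horizontal line.

Now apply Lemma~\ref{baire} with $\U(z')$ on each rectangle, and with $\U(\bar z)$ on the complement in $O$ of the closed rectangles. On a rectangle the result is within $\operatorname{diam}\U(z')$ of $z'$ almost everywhere. By weak-$*$ continuity its $z^0$ component obeys this bound at every time in the rectangle. These diameters tend to zero as $j\to\infty$, and the claim follows.
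\end{proof}

\section{Weak shocks of general systems}

We return to \eqref{cl} and put
\[
Q_i=\tfrac12D^2f(r_i,r_i),\qquad d_i=\tfrac12D^2\eta(r_i,r_i)>0 .
\]
We work near a state $u_*$ at which
\begin{equation}\label{hyp}
l_kQ_k\ne0\qquad\text{and}\qquad Q_1,\dots,Q_n\text{ are linearly independent.}
\end{equation}
The first condition is genuine nonlinearity of the $k$-th family.

For $z=(u,F)\in V_1$ define coordinates $a_i$ by $F-f(u)=\sum a_iQ_i(u)$; there is no $Z$. Split $z$ into $z\pm\delta(r_i,\lambda_ir_i)$ with $\delta^2=a_i/2$. Since
\[
F\pm\delta\lambda_ir_i-f(u\pm\delta r_i)=F-f(u)-\delta^2Q_i(u)+O(\delta^3),
\]
property (S) holds. This splitting changes the mean of $\eta(u)+\sum a_id_i(u)$ by $O(|a|^{3/2})$. As $|a|$ decreases geometrically, the limit in Lemma~\ref{slices} exists, and for an $\omega$-balanced state
\begin{equation}\label{etabar}
\bar\eta=\eta(u)+\sum a_id_i(u)+O(|a|^{3/2}).
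\end{equation}
So the available pairs $(Q,d_0)$ include the positive combinations of the $(Q_i,d_i)$.

We next test \eqref{test} with $(Q_k,d_k)$. Write $r=r_k$ and $l=l_k$. The $k$-th Hugoniot curve through $u$, parametrized by $y=l(u)(u'-u)$, is
\[
u'=u+yr+\tfrac12y^2\tilde r+O(y^3),\qquad\tilde r=\sum_{i\ne k}\frac{l_iD^2f(r,r)}{\lambda_k-\lambda_i}\,r_i .
\]
Since $D^2\eta(r,\tilde r)=0$, Taylor expansion gives
\begin{equation}\label{ratio}
\frac{\eta(u'|u)}{l\,f(u'|u)}\cdot\frac{lQ_k}{d_k}=1+\frac{\kappa(u)}3\,y+O(y^2),
\end{equation}
where
\begin{equation}\label{kappa}
\kappa=\frac{D^3\eta(r,r,r)}{D^2\eta(r,r)}-\frac{lD^3f(r,r,r)+3\,lD^2f(r,\tilde r)}{lD^2f(r,r)} .
\end{equation}

Consider a Lax $k$-shock near $u_*$, of strength $\delta=|[u]|$. For $i<k$, \eqref{Phi} and the orthogonality of the eigenvectors give $\Psi_+r_i(u_-)=[D\eta]\,r_i(u_-)=O(\delta^2)$. Also $\Psi_+[u]=\eta(u_-|u_+)=O(\delta^2)$, and $\Psi_+r_i(u_+)=0$ for $i>k$. Hence $\Psi_+=O(\delta)$, and $\Psi_+r_i(u_+)=O(\delta^2)$ for all $i\ne k$.

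Thus $b_+$ is a multiple of $l(u_+)$ up to an error $O(\delta^2)$. Identity \eqref{key} determines that multiple to the same accuracy, because $l\,f(u_-|u_+)$ is of exact order $\delta^2$. The same argument applies to $b_-$. With $y=l(u_+)(u_--u_+)$ we have $l(u_-)(u_+-u_-)=-y+O(y^2)$, and \eqref{ratio} yields
\begin{equation}\label{sides}
\frac{b_\pm Q_k(u_\pm)}{d_k(u_\pm)}=1\pm\frac{\kappa(u_+)}3\,y+O(y^2).
\end{equation}
If $\kappa\ne0$, one of these two numbers exceeds one. This leads to our first main result.

\begin{theo}\label{general}
Suppose that \eqref{hyp} holds at $u_*$ and that $\kappa(u_*)\ne0$. Then $u_*$ has a neighbourhood $\mathcal N$ with the following property. Let $\bar u$ be a weak solution of \eqref{cl} which, near $(t_0,x_0)$ and for $t\ge t_0$, is continuous up to each side of a $C^1$ curve $x=X(t)$ through that point. If its one-sided limits at $(t_0,x_0)$ lie in $\mathcal N$ and form a Lax $k$-shock, then $\bar u$ violates the entropy rate criterion at $t_0$.
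\end{theo}

\begin{proof}
Take $(t_0,x_0)=(0,0)$, so that $X'(0)=s$. Choose $\mathcal N$ so small that \eqref{majda} holds, that one of the numbers in \eqref{sides} exceeds one, and that $Q_*=\sum Q_i(u_*)$ has coordinates in $(\frac12,2)$ in each basis $\{Q_i(u)\}$, $u\in\mathcal N$. By reflection we may assume that $b_+Q_k(u_+)>d_k(u_+)$.

Take $\alpha_k=1$ and the other $\alpha_i$ positive and small. Then
\[
R(w,\e)=\e\sum\alpha_iQ_i(w),\qquad d(w,\e)=\e\sum\alpha_id_i(w)
\]
satisfy \eqref{test}. Fix $\sigma$ with $\Gamma'(0)<0$. Use Hugoniot curves in Proposition~\ref{fan}, so that the fan is piecewise constant.

We need some room to absorb the variation of $\bar u$. Let $L$ exceed all the wave speeds in absolute value. For $0<\e'\ll\e$ solve
\[
f(u_\pm')+\e'Q_*-f(u_\pm)=\pm L(u'_\pm-u_\pm),\qquad u_\pm'=u_\pm+O(\e').
\]
The implicit function argument of Proposition~\ref{fan} also gives a fan with end states $u'_\pm$, whose states and speeds are within $O(\e')$ of those of $U_\e$. Use this fan for $|\xi|<L$, adding the constant $\e'Q_*$ to its flux. Use $(u_\pm,f(u_\pm))$ for $\pm\xi>L$.

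The result $(U,F)(\xi)$ is a piecewise constant solution of \eqref{L}. Its values for $|\xi|<L$ are $\omega$-balanced, with $\omega$ independent of $\e$ and $\e'$. By \eqref{etabar},
\begin{equation}\label{neg}
\int_{-L}^L\big(\bar\eta(U,F)-\eta(U_0)\big)\dd\xi=\Gamma(\e)+O(\e^{3/2})+O(\e').
\end{equation}
Fix $\e$, and then $\e'$, so that this is negative.

Put $W^0=U-U_0$ and $W^1=F-f(U_0)$. These vanish for $|\xi|>L$. With $\xi=s+(x-X(t))/t$, define
\[
z_0=\big(\bar u+W^0(\xi),\ f(\bar u)+W^1(\xi)+(X'(t)-s)W^0(\xi)\big).
\]
This solves \eqref{L} for small $t>0$. The curves on which $\xi$ equals $s$, $\pm L$ or a jump speed of $(U,F)$ divide the region $|\xi|<L$ into finitely many sectors. In each sector $z_0$ is continuous, and it tends at the origin to the corresponding value of $(U,F)$.

For a short time we may therefore apply Lemma~\ref{slices} in each sector. We obtain a weak solution $u$ of \eqref{cl} that equals $\bar u$ outside the sectors. For this solution $H(t)/t$ tends to the negative number \eqref{neg}.
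\end{proof}

For a single equation the hypotheses reduce to $f''\ne0$ and $(\eta''/f'')'\ne0$ at $u_*$. For a symmetric system, with $f=\nabla\psi$ and $\eta=|u|^2/2$, use an orthonormal eigenbasis at $u_*$. The hypotheses then say that $\psi_{kkk}\ne0$, that $\det(\psi_{jii})_{j,i}\ne0$, and that $\psi_{kkkk}$ avoids one value determined by the lower derivatives. They hold on an open dense set of $4$-jets, and this is the sense in which they are generic. We do not claim that the competitor in Theorem~\ref{general} is an entropy solution.

\section{Shocks of any strength in gas dynamics}

Gas dynamics does not satisfy the second condition in \eqref{hyp}, since the mass flux is linear. Nevertheless a stronger result holds for it. We consider
\begin{equation}\label{euler}
\rho_t+m_x=0,\qquad m_t+(\rho v^2+p)_x=0,\qquad E_t+\big((E+p)v\big)_x=0,
\end{equation}
with $m=\rho v$, $E=\rho(e+v^2/2)$ and specific volume $\tau=1/\rho$.

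In the \emph{full} system $p=(\gamma-1)\rho e$ with $\gamma>1$. The temperature is $T=p/\rho$, the specific entropy is $S=(\gamma-1)^{-1}\log e-\log\rho$, and $(\eta,q)=-S(\rho,m)$.

The \emph{isentropic} system consists of the first two equations, with $p=A\tau^{-\gamma}$ and $\gamma\ge1$. Here $e=A\tau^{1-\gamma}/(\gamma-1)$, or $e=-A\log\tau$ if $\gamma=1$, and $(\eta,q)=(E,(E+p)v)$. In both systems $c=(\gamma p/\rho)^{1/2}$ is the sound speed.

\begin{theo}\label{gas}
Consider the full system with $\gamma>1$, or the isentropic system with $1\le\gamma<3$. Let $\bar u$ be any Lax shock between two constant non-vacuum states. Then there are a constant $\Gamma<0$ and a bounded entropy solution $u$ on $(0,\infty)\times\R$, bounded away from vacuum and with the same initial data, such that
\[
H(t)=\Gamma t\quad\text{for a.e. }t>0,\qquad H'(0+)=\Gamma .
\]
For the isentropic system with $\gamma>3$ the same conclusion holds with $u$ a weak solution.
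\end{theo}

In the wedge we use solutions of all three equations \eqref{euler} that lie on one isentrope $p=p(\tau)$, $e=e(\tau)$. These serve for both systems. For $z\in V_2$ with $\rho>0$ put $u=(\rho,m)$, $P=\Pi-\rho v^2$ and
\begin{gather*}
\e=\tau E-\tfrac12v^2-e(\tau),\qquad g=G-(E+P)v,\\
a_\pm=\frac12\Big(\e\pm\frac g{\rho c}\Big),\qquad Z=\tau\big(P-p(\tau)\big)-\frac{\gamma+1}2\,\e .
\end{gather*}
Then $(u,a_+,a_-,Z)$ are coordinates, and $K=\{a=0,\ Z=0\}$ consists of the exact states on the isentrope. One may think of $a_\pm$ as the energies of sound moving to the right and to the left. When $\gamma=3$ we have $Z=\tau(\Pi-2E)$; in that case we work in $V_3$ and omit $Z$.

The Lagrangian counterparts of $\e,g,Z$, the reduction of $\e$ by successive splittings, and the special role of $\gamma=3$ are found in Lorent and Peng \cite{LP}. Their splitting theorem is stated for $|g|$ at most a fixed multiple of $\e$. We need the whole range $|g|<\rho c\,\e$, so we give a direct proof.

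\begin{prop}\label{split}
Property {\rm(S)} holds in these coordinates, locally uniformly in $A$.
\end{prop}

\begin{proof}
A subscript $0$ refers to the state to be split. Let $j=\pm\rho_0c_0$, so that $j^2=-p'(\tau_0)$. Put $\lambda=v_0-j\tau_0$ and $\pi_0=P_0-p(\tau_0)$, and note that $\pi_0=O(\e_0)$. For real $\mu$ consider the curve
\begin{gather*}
\tau=\tau_0+y,\qquad v=v_0+jy,\qquad P=P_0-j^2y,\\
\tau E=\tau_0E_0+\big(jv_0-p(\tau_0)+\mu\big)y,\qquad G=G_0+\lambda(E-E_0).
\end{gather*}
Along it $m-\lambda\rho=j$ and $\Pi-\lambda m=jv+P$ are constant, and $E$ is affine in $\rho$. So it is a straight line with direction in $\Lambda$. Substitution gives
\begin{equation}\label{line}
\begin{gathered}
\e=\e_0+\mu y-\tfrac12j^2y^2-e(\tau|\tau_0),\qquad g=g_0-j(\mu+\pi_0)y+j^3y^2,\\
Z=Z_0+\alpha y+\zeta(y),
\end{gathered}
\end{equation}
where $\alpha=\pi_0-(\gamma+1)\mu/2$ is at our disposal and
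\[
\zeta(y)=\frac{\gamma+1}2\Big(\frac{j^2y^2}2+e(\tau|\tau_0)\Big)-\tau\,p(\tau|\tau_0).
\]
The relations $e'=-p$, $\tau p''=-(\gamma+1)p'$ and $\tau p'''=-(\gamma+2)p''$ give
\[
\zeta(y)=\zeta_3y^3+O(y^4),\qquad\zeta_3=\frac{\gamma-3}{12}\,p''(\tau_0).
\]

To halve $a_\pm$, take $j=\mp\rho_0c_0$ and define $\delta>0$ by $j^2\delta^2=a_\pm/2$. The state is balanced, so $\delta^2$ is comparable to $\e_0$, and $Z_0=O(\delta^4)$.

Suppose that $\gamma\ne3$. Choose $\alpha$ so that $Z(\delta)=0$; then $\alpha=-\zeta_3\delta^2+O(\delta^3)$. For $\delta/2\le y\le2\delta$,
\[
Z(-y)=\zeta_3\,y(\delta^2-y^2)+O(\delta^4).
\]
Hence $Z$ has another zero at $-\delta+O(\delta^2)$. We take these two zeros as the endpoints.

If $\gamma=3$, then $2e=\tau p$ and $\tau_0j^2=3p(\tau_0)$, and these give $\zeta\equiv0$. We take $\alpha=0$, so that the line lies in $V_3$, and we take the endpoints $y=\pm\delta$.

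In both cases $\mu=O(\delta^2)$. By \eqref{line}, at each endpoint
\[
\e=\e_0-j^2\delta^2+O(\delta^3),\qquad g=g_0+j^3\delta^2+O(\delta^3).
\]
So the chosen one of $a_\pm$ is halved and the other is unchanged, up to $O(\delta^3)$.
\end{proof}

Fix $\theta\in(-1,1)$. For small $\e>0$, Lemmas~\ref{hull} and \ref{slices} now apply to the states
\begin{equation}\label{wedge}
Z=0,\qquad g=\theta\rho c\,\e ,
\end{equation}
which are $\frac12(1-|\theta|)$-balanced. For the isentropic system such a state has
\begin{equation}\label{Ris}
R=\rho\e\Big(0,\frac{\gamma+1}2\Big),\qquad d=\rho\e .
\end{equation}

For the full system, given $w=(\rho,m,E)$ and $\e$, use the isentrope on which $e(\tau)=\tau E-v^2/2-\e$. Call its specific entropy $S_w$. The pressure on this isentrope is $p(w)-(\gamma-1)\rho\e$, so that $P=p(w)+(3-\gamma)\rho\e/2$. Hence
\begin{equation}\label{Rfull}
\begin{gathered}
R=\rho\e\Big(0,\ \frac{3-\gamma}2,\ \frac{3-\gamma}2v+\theta c\Big)+O(\e^2),\\
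d=\rho\big(S(w)-S_w\big)=\frac{\rho\e}T+O(\e^2).
\end{gathered}
\end{equation}

Reflections and Galilean transformations leave $H$ unchanged. We may therefore assume that the shock is a $1$-shock with $v_+=0$. Then $-c_+<s<0$, $v_->0$ and $\tau_->\tau_+$.

\begin{prop}\label{isen}
For the isentropic system \eqref{majda} holds. The wedge \eqref{Ris} satisfies $b_+Q>d_0$ at $u_+$ if $\gamma<3$, and $b_-Q>d_0$ at $u_-$ if $\gamma>3$.
\end{prop}

\begin{proof}
The vectors $[u]$ and $r_2(u_+)$ are parallel to $(1,s)$ and $(1,c_+)$, which gives \eqref{majda}. We have
\[
\eta(u_-|u_+)=\mathcal K+\mathcal P,\qquad f(u_-|u_+)=\big(0,\ 2\mathcal K+(\gamma-1)\mathcal P\big),
\]
where, by the jump conditions,
\[
\mathcal K=\tfrac12\rho_-[v]^2=\tfrac12\rho_-(p_+-p_-)(\tau_--\tau_+),\qquad\mathcal P=\rho_-\,e(\tau_-|\tau_+).
\]
By \eqref{key}, the inequality $b_+Q>d_0$ reads $(\gamma+1)(\mathcal K+\mathcal P)>4\mathcal K+2(\gamma-1)\mathcal P$. This is $(3-\gamma)(\mathcal P-\mathcal K)>0$. Since $p(\tau)$ is strictly convex,
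\[
\mathcal P-\mathcal K=\rho_-\left(\frac{p_++p_-}2(\tau_--\tau_+)-\int_{\tau_+}^{\tau_-}p\dd\tau\right)>0 .
\]
Exchanging the two states reverses the sign of the bracket, and this gives the assertion for $\gamma>3$.
\end{proof}

\begin{prop}\label{full}
For the full system \eqref{majda} holds. The wedge \eqref{Rfull} satisfies $b_+Q>d_0$ whenever $\theta c_+$ is sufficiently close to $s$.
\end{prop}

\begin{proof}
Let $h=e+p\tau$ be the enthalpy. The jump conditions give
\[
h_-+\tfrac12v_-^2-h_+=sv_-,\qquad p_+-p_-=\rho_-(v_--s)v_- .
\]
Since $v_+=0$, the matrix $Df_+$ maps $(\rho,m,E)$ to $(m,(\gamma-1)E,h_+m)$, and $D\eta_+=(h_+/T_+-S_+,\,0,\,-1/T_+)$. Therefore
\begin{align*}
f(u_-|u_+)&=\rho_-v_-^2\Big(0,\frac{3-\gamma}2,s\Big),\\
\eta(u_-|u_+)&=\rho_-[S]+\frac{E_--\rho_-h_++p_+}{T_+}=\rho_-[S]+\frac{\rho_-v_-^2}{T_+} .
\end{align*}

Condition \eqref{majda} says that $l_1(u_+)[u]\ne0$, or equivalently that $l_1(u_+)f(u_-|u_+)\ne0$. As $l_1(u_+)$ is parallel to $(0,-c_+,\gamma-1)$, it suffices that
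\[
\frac{3-\gamma}2+(\gamma-1)\frac{|s|}{c_+}>0 .
\]
This is clear for $\gamma\le3$. For $\gamma>3$ it follows from the classical bound $s^2/c_+^2>(\gamma-1)/(2\gamma)>1/4$ on the downstream Mach number.

Now $Q=\rho_+\big(0,(3-\gamma)/2,\theta c_+\big)$ and $d_0=\rho_+/T_+$. When $\theta c_+=s$, the vector $Q$ is a multiple of $f(u_-|u_+)$, and \eqref{key} gives
\[
b_+Q-d_0=\frac{\rho_+(S_+-S_-)}{v_-^2}>0 .
\]
The inequality persists for nearby $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gas}]
Consider first the full system, or the isentropic system with $\gamma<3$. By Propositions~\ref{isen} and \ref{full} there is $\theta\in(-1,1)$ with $\theta c_+>s$ for which \eqref{test} holds. Choose $\sigma$ so close to $s$ that
\[
s<\sigma<\min(\theta c_+,0),\qquad\Gamma'(0)<0 .
\]
For small $\e>0$ take the fan of Proposition~\ref{fan}, with admissible small waves, and let $\bar z$ be the state \eqref{wedge} in its wedge.

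On $K$ the entropy pair is a linear function of $z$. It is $(E,G)$ for the isentropic system and $-S_w(\rho,m)$ for the full one. So the limit in Lemma~\ref{slices} exists and equals $\eta(w)+d$. Apply that lemma in the wedge with $z_0=\bar z$ and $t_1=\infty$. We obtain a weak solution $u$ with the prescribed data and with values close to $u_\pm$, for which $H'(0+)=\Gamma(\e)<0$. The perturbation $\varphi$ solves \eqref{L} and vanishes outside the wedge, so $\int\varphi^0\dd x=0$ at each time. By the linearity just noted, $H(t)=\Gamma(\e)t$ for a.e.\ $t$.

For the same reason $\varphi$ contributes nothing to $\eta(u)_t+q(u)_x$. The entropy inequality need only be checked on the two edges of the wedge, using the mean entropy $\eta(w)+d$ and the mean entropy flux $\bar q$ inside. On the edge $x=s't$ it holds for small $\e$, because the original shock dissipates strictly.

For the other edge we claim that
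\begin{equation}\label{qbar}
\bar q=q(w)+D\eta(w)R+\theta c_+d+O(\e^2).
\end{equation}
Recall that the mean velocity in the wedge is $O(\e)$. Up to $O(\e^2)$, the isentropic system has $\bar q=q(w)+g$, $D\eta\,R=0$ and $g=\theta c_+d$. To the same accuracy, the full system has $\bar q=q(w)$ and $D\eta\,R=-g/T_+=-\theta c_+d$. This proves \eqref{qbar}. By \eqref{RH}, \eqref{small} and \eqref{qbar}, the entropy production on $x=\sigma t$ is
\[
q(u_r)-\bar q-\sigma\big(\eta(u_r)-\eta(w)-d\big)=(\sigma-\theta c_+)\,\e d_0+O(\e^2)<0 .
\]
Hence $u$ is an entropy solution.

For the isentropic system with $\gamma>3$, take $\theta=0$ and put the wedge on the left of the shock. Proposition~\ref{isen} and the construction above give a weak solution with the stated $H$.
\end{proof}

At any time $t_0>0$, each shock in a classical Riemann solution of gas dynamics lies between two constant states. Theorem~\ref{gas} can be applied there for a short time. So in the cases it covers, every Riemann solution that contains a shock violates the criterion at every positive time.

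The solutions of Theorem~\ref{gas}, extended as constants in the other variables, also solve the equations in any number of dimensions. In particular the conclusion of the first main theorem of \cite{CFKM} holds for every $\gamma>1$ and every planar shock, which includes the range conjectured there.

Our results make no assertion about the isentropic system with $\gamma=3$, or about general systems at states where $\kappa=0$.

\section*{Data availability statement}
No data were generated or used in this work.

\end{document}
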